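# Sharp dispersive decay for the subcritical almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|e^{-itH}\|_{\ell^1\to\ell^\infty}\le C|t|^{-1/3}$ for the almost Mathieu operator with any coupling $0<|\lambda|<1$, almost every frequency and every phase. The rate is optimal. The same holds for subcritical analytic one-frequency potentials and for small analytic multi-frequency potentials. For every Diophantine frequency we lose at most a factor $2^{\log^*t}$, which grows more slowly than any iterated logarithm.

## 1. Introduction

Let $V:\mathbb T^d\to\mathbb R$ be analytic, and let $1,\alpha_1,\dots,\alpha_d$ be rationally independent. Consider
$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V(\theta+n\alpha)\psi_n,\qquad \mathcal D(t)=\|e^{-itH}\|_{\ell^1\to\ell^\infty}.$$
The almost Mathieu operator is the case $V(\theta)=2\lambda\cos2\pi\theta$. As a function of $\theta$, $\mathcal D(t)$ is lower semicontinuous and invariant under a minimal rotation, so it is constant. It is even in $t$ and at most $1$, so we take $t\ge3$.

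### Previous results

The rate $t^{-1/3}$ is known for the free operator [SK] and for periodic potentials [DFY]. It is also known, on the continuous subspace, for decaying perturbations of discrete Schrödinger and Dirac operators [PS, EKT, KT]. For aperiodic almost periodic operators, the best results I know are the following.

- Bambusi and Zhao [BZ] proved $\mathcal D(t)\le Ct^{-1/3}\exp(C(\log\log t)^2)$ for Diophantine $\alpha$ and sufficiently small analytic $V$.
- Black, Damanik, Fillman and Young [BDFY] proved the rate $t^{-1/3+\varepsilon}$ for limit-periodic operators in the Pastur–Tkachenko class. They note that this is only the second aperiodic class with such an estimate.
- Wang and Zhou [WZ] proved sharp $t^{-1/2}$ decay of the *diagonal* entries of $e^{-itH}$ for subcritical operators with Diophantine frequency. This does not bound $\mathcal D(t)$.

### New results

Write $\|\cdot\|$ for the distance to $\mathbb Z$ and $|m|$ for the maximum norm. The frequency $\alpha$ is *Diophantine* if $\|m\cdot\alpha\|\ge c|m|^{-C}$ for all $m\ne0$. For $d=1$ put $\beta(\alpha)=\limsup_{m\to\infty}m^{-1}\log(1/\|m\alpha\|)$. On each spectral gap the integrated density of states equals $m\cdot\alpha$ mod $1$ for some $m\in\mathbb Z^d$, the *label* of the gap.

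Call $(V,\alpha)$ **admissible** if:

- **(H1)** the Lyapunov exponent vanishes on the spectrum;
- **(H2)** the integrated density of states is Hölder continuous;
- **(H3)** the gap with label $m\neq0$ has length at most $Ce^{-c|m|}$.

Admissibility is known in three cases.

1. The almost Mathieu operator with $0<|\lambda|<1$ and $\beta(\alpha)=0$: see [BJ] and [LYZZ, Theorem 1.5].
2. One-frequency operators with $\beta(\alpha)=0$ whose whole spectrum is subcritical in the sense of [Av]: see [LYZZ, Theorem 1.4]. The "typical" potentials there are those without critical energies.
3. Diophantine $\alpha\in\mathbb R^d$ and sufficiently small analytic $V$: see [El, HA] and [LYZZ, Theorem 1.2].

In the first two cases, [LYZZ] gives (H3) and homogeneity of the spectrum. Then (H2) follows from (H1), the Thouless formula and fact (P1) below.

Let $\log^*t$ be the number of times the logarithm must be applied to $t$ to reach a value at most $1$.

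**Theorem A.** Fix an analytic $V$.

**(a)** For Lebesgue almost every $\alpha$ such that $(V,\alpha)$ is admissible,
$$\mathcal D(t)\le Ct^{-1/3}\qquad\text{and}\qquad\limsup_{t\to\infty}t^{1/3}\mathcal D(t)>0 .$$
In particular, this holds for the almost Mathieu operator for each $0<|\lambda|<1$, almost every $\alpha$ and all $\theta$.

**(b)** If $(V,\alpha)$ is admissible and $\alpha$ is Diophantine, then $\mathcal D(t)\le C\,2^{\log^*t}\,t^{-1/3}$.

**(c)** If $(V,\alpha)$ is admissible, $d=1$ and $\beta(\alpha)=0$, then $\mathcal D(t)\le C_\varepsilon(\log t)^\varepsilon t^{-1/3}$ for every $\varepsilon>0$.

Some arithmetic condition is necessary: the almost Mathieu operator has no power decay when $e^{-2\beta(\alpha)/3}<|\lambda|<1$ [WZ, Theorem 1.3]. I do not know whether the factor in (b) can be removed for *every* Diophantine frequency.

Theorem A rests on a deterministic result. Let $J$ be a bounded Jacobi matrix on $\ell^2(\mathbb Z)$ with spectrum $\Sigma$. Let $\psi^\pm(z)$ be its Weyl solutions, normalized by $\psi_0^\pm=1$. We call $J$ *reflectionless* if $\psi^-(E+i0)=\overline{\psi^+(E+i0)}$ for almost every $E\in\Sigma$.

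Let $[E_-,E_+]$ be the convex hull of $\Sigma$ and put $G_0=\mathbb R\setminus[E_-,E_+]$. List the bounded gaps as $G_j=(a_j,b_j)$, with lengths $\gamma_1\ge\gamma_2\ge\cdots$. Put $\gamma_0=1$, $\Lambda_0=2$ and
$$\Lambda_j=2+\max_{0\le i<l\le j}\operatorname{dist}(G_i,G_l)^{-1}.$$
We assume the separation condition
$$\Lambda_j\le C_\varepsilon\gamma_j^{-\varepsilon}\quad\text{for all $j$ and every }\varepsilon>0. \tag{S}$$

**Theorem B.** Let $J$ be reflectionless and satisfy (S). Put $\mathcal D(t)=\|e^{-itJ}\|_{\ell^1\to\ell^\infty}$.

**(a)** If only finitely many gaps are critical (Definition 2), then $\mathcal D(t)\le Ct^{-1/3}$ and $\limsup t^{1/3}\mathcal D(t)>0$.

**(b)** If $\Lambda_j\le C\log^C(2+1/\gamma_j)$, then $\mathcal D(t)\le C\,2^{\log^*t}t^{-1/3}$.

**(c)** In all cases, $\mathcal D(t)\le C_\varepsilon(\log t)^\varepsilon t^{-1/3}$ for every $\varepsilon>0$.

Part (c) also improves the loss in [BDFY] from $t^\varepsilon$ to $(\log t)^\varepsilon$; see Section 7.

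### Method

We follow the idea of Kopylova and Teschl [KT]. They use Jost solutions to write the propagator as an oscillatory integral whose amplitude has bounded variation, uniformly in both lattice sites. They then isolate the inflection points of the phase and apply van der Corput's lemma.

Here Weyl solutions replace Jost solutions, and the factorization theory of Sodin and Yuditskii [SY] controls the amplitude. The positivity of the third derivative of the quasi-momentum comes from [DFY]. The estimates of products over gaps are of Craig's type [Cr].

The new difficulty is that there are infinitely many inflection points. We show that their contributions are summable unless gaps keep falling almost exactly on inflection points created by larger gaps. Section 6 excludes this for almost every frequency, by a semialgebraic argument in the spirit of [BG].

## 2. The quasi-momentum

In Sections 2–5 we assume the hypotheses of Theorem B, and constants depend only on $\Sigma$. Since $\Lambda_j\ge2$, constant factors are absorbed into $\Lambda_j^{\pm C}$. Put
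$$d_j(E)=\operatorname{dist}(E,G_j),\qquad\Sigma_j=\mathbb R\setminus(G_0\cup\dots\cup G_j).$$
The set $\Sigma_j$ consists of $j+1$ *bands* of length at least $c/\Lambda_j$. Hence $j+1\le C\Lambda_j$, and (S) gives, for fixed $b,s>0$ and $j\ge1$,
$$\sum_{l\ge j}\Lambda_l^b\gamma_l^s\le C_{b,s}\,\gamma_j^{s/2}.\tag{1}$$
Suppose $E\in[E_-,E_+]$ has distance at least $c/\Lambda_j$ from the bounded gaps $G_l$, $l\in S$. Since the gaps are disjoint,
$$\prod_{l\in S}\Big(1+\frac{\gamma_l}{d_l(E)}\Big)=\exp\sum_{l\in S}\int_{G_l}\frac{ds}{|s-E|}\le\Lambda_j^C.\tag{2}$$

The set $\Sigma$ is *homogeneous*: $|\Sigma\cap(E-r,E+r)|\ge cr$ for $E\in\Sigma$ and small $r$. Indeed, among the gaps meeting this interval, the one of least index covers at most half of it. Every other one satisfies $2r\Lambda_j\ge1$, so their total length is at most $4r^2\sum\Lambda_j^2\gamma_j\le Cr^2$.

Let $\Omega=\widehat{\mathbb C}\setminus\Sigma$, with Green function $g(z,\mu)$ and harmonic measure $\omega_z$. Put
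$$g(z)=g(z,\infty),\quad\nu=\omega_\infty,\quad k(E)=\pi\nu((-\infty,E]),\quad R_\nu(z)=\int\frac{d\nu(s)}{s-z}.$$
We use the following known facts about homogeneous sets.

**(P1)** The function $g$ is continuous and vanishes on $\Sigma$. There is $\eta\in(0,1)$ such that, for $E\in\Sigma$ and $r>0$,
$$\omega_z(\{s:|s-E|\ge r\})\le C(|z-E|/r)^\eta,\qquad\nu([E-r,E+r])\le Cr^\eta .$$
These are the standard consequences of the capacity density condition [An], which homogeneity implies.

**(P2)** The domain $\Omega$ is of Widom type: $\sum_{j\geq1}\max_{G_j}g<\infty$. The measure $\nu$ is absolutely continuous, and $R_\nu(E+i0)=ik'(E)$ almost everywhere on $\Sigma$. Every reflectionless $J$ with spectrum $\Sigma$ has purely absolutely continuous spectrum. See [SY, PR, VY].

**(P3)** [SY, Theorem D] Let $w$ be meromorphic in $\Omega$, with $\operatorname{Im}w(z)/\operatorname{Im}z>0$ off the real axis. Suppose its poles satisfy the Blaschke condition; by (P2) this holds if there is at most one in each gap. Then $w$ has bounded characteristic and no singular inner factor. Thus $\log|w|$ is the harmonic extension of its boundary values, plus the Green functions of its poles, minus those of its zeros.

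The function
$$\Theta(z)=\pi+i\int\log(z-s)\,d\nu(s)-i\log\operatorname{cap}\Sigma$$
is analytic in $\mathbb C_+$ and continuous up to $\mathbb R$. It satisfies $\operatorname{Im}\Theta=g$, and $\operatorname{Re}\Theta=k$ on $\mathbb R$.

Let $R_{nn'}(z)=\langle\delta_n,(J-z)^{-1}\delta_{n'}\rangle$. The Herglotz functions $R_{nn}$ and $R_\nu$ are purely imaginary almost everywhere on $\Sigma$. By the exponential Herglotz representation, each has the form
$$\frac{-1}{\sqrt{(z-E_-)(z-E_+)}}\prod_{j\ge1}\frac{z-\mu_j}{\sqrt{(z-a_j)(z-b_j)}},\qquad\mu_j\in[a_j,b_j].\tag{3}$$
For $R_\nu$, the point $\mu_j$ is the critical point $c_j$ of $g$ in $G_j$.

**Lemma 1.** For $j\ge1$ and $s\in G_j$,
$$g'(s)=\frac{Q_j(s)(c_j-s)}{\sqrt{(s-a_j)(b_j-s)}},\qquad\Lambda_j^{-C}\le Q_j\le\Lambda_j^C .$$
Moreover,
$$\operatorname{dist}(c_j,\Sigma)\ge c\gamma_j,\qquad\Lambda_j^{-C}\le\frac{g(s)}{\sqrt{(s-a_j)(b_j-s)}}\le\Lambda_j^C .$$
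On $G_0$ we have $g\le C\operatorname{dist}(\cdot,\Sigma)^{1/2}$, with a matching lower bound near $E_\pm$.

*Proof.* On the gaps $g'=-R_\nu$, so $Q_j$ is the modulus of the product of the other factors in (3). The $l$th factor has modulus between $(1+\gamma_l/d_l)^{-1/2}$ and $(1+\gamma_l/d_l)^{1/2}$.

For $l>j$ we have $\gamma_l/d_l\le\gamma_l\Lambda_l$ on $G_j$, so the product of these factors is comparable to $1$. The product of the remaining factors lies between $\Lambda_j^{-C}$ and $\Lambda_j^C$ by (2), and its logarithmic derivative is $O(j\Lambda_j)$. Since $j\Lambda_j\gamma_j\le C$, we also get $\sup Q_j\le C\inf Q_j$.

The identity $\int_{G_j}g'=0$ now says that $c_j$ is the barycenter of a probability measure comparable to the arcsine law on $G_j$. Hence $\operatorname{dist}(c_j,\Sigma)\ge c\gamma_j$. Integrating $g'$ from each endpoint towards $c_j$ gives the bounds on $g$. On $G_0$ the whole infinite product is comparable to $1$, which gives the last assertion. ∎

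For real $E\notin\overline{G_j}$ define
$$f_j(E)=\frac1\pi\int_{G_j}\frac{g(s)\,ds}{(s-E)^2},\qquad p_j=f_0+\dots+f_j .$$
In $\mathbb C_+$, $g$ is the Poisson integral of its boundary values. So $g(E+iy)/y$ increases to $\sum f_j(E)$ as $y\downarrow0$. Also $\partial_yg=\operatorname{Im}R_\nu$. Therefore
$$k'=\sum_{j\ge0}f_j\quad\text{almost everywhere on }\Sigma.\tag{4}$$

We have $f_j>0$ and $f_j''>0$. Also $f_0,f_0''\ge c_0>0$ on $(E_-,E_+)$. Together with Lemma 1, this shows that **$p_j'$ increases from $-\infty$ to $+\infty$ on each band of $\Sigma_j$, at rate at least $c_0$.**

For $j\ge1$ and $0\le r\le3$, Lemma 1 gives
$$\frac{\Lambda_j^{-C}\gamma_j^2}{(d_j+\gamma_j)^{2+r}}\le|f_j^{(r)}|\le\frac{\Lambda_j^C\gamma_j^2}{d_j^{2+r}},\qquad\int_{\mathbb R\setminus G_j}f_j\le\Lambda_j^C\gamma_j.\tag{5}$$
For $E\in[E_-,E_+]$ and $0<h\le1$ we also have the crude bound
$$\int_{|s-E|\ge h}\frac{g(s)\,ds}{|s-E|^{2+r}}\le Ch^{-1-r}.\tag{6}$$

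Finally,
$$f_j^3\le\Lambda_j^C|f_j'|\quad(j\ge1),\qquad p_j^3\le\Lambda_j^C(1+|p_j'|)\quad(j\ge0).\tag{7}$$
To see this, let $f$ be the contribution to $p_j$ of one component of $\mathbb R\setminus\Sigma_j$. On that component $g(s)\le\Lambda_j^C|s-E|^{1/2}$. Splitting the integral at $|s-E|=h$ gives $f\le h|f'|+\Lambda_j^Ch^{-1/2}$ for every $h>0$. The choice $h=|f'|^{-2/3}$ proves $f^3\le\Lambda_j^C|f'|$. For $p_j$, apply this to the component nearest to $E$. The other components are at distance at least $c/\Lambda_j$, and (6) applies to them.

**Definition 2.** Put $\delta=\eta/64$ and, for $j\geq 1$,
$$\epsilon_j=\sum_{l\ge j}\gamma_l^\delta\le C\gamma_j^{\delta/2}.$$
The gap $G_j$ is **critical** if $|p_{j-1}'(a_j)|\le\epsilon_j$.

## 3. The propagator as an oscillatory integral

For an interval $I$, write $\|A\|_I=\sup_I|A|+\operatorname{Var}_IA$. This norm is submultiplicative. For $\mu$ in a bounded gap put
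$$\varphi_\mu(E)=\begin{cases}\omega_\mu((E,\infty)),&E>\mu,\\-\omega_\mu((-\infty,E)),&E<\mu.\end{cases}$$
If $\mu$ is a gap endpoint, put $\varphi_\mu=0$ and $g(\cdot,\mu)=0$.

**Lemma 3.** Let $x=n-n'\ge0$. Let $\mu_j$ and $\mu_j'$ be the points in (3) for $R_{nn}$ and $R_{n'n'}$. There are signs $\sigma_j,\sigma_j'$ such that, with
$$A_j(E)=\frac{\sqrt{|E-\mu_j||E-\mu_j'|}}{|E-c_j|}\exp\Big(\frac{i\pi}2\big(\sigma_j\varphi_{\mu_j}(E)+\sigma_j'\varphi_{\mu_j'}(E)\big)\Big),$$
every bounded Borel function $h$ satisfies
$$\langle\delta_n,h(J)\delta_{n'}\rangle=\pm\frac1\pi\int_\Sigma h\cdot\operatorname{Re}\Big(e^{ixk}\prod_{j\ge1}A_j\Big)\,dk .$$
Uniformly in $n,n'$, we have
$$\|A_j-1\|_I\le C\Big(\frac{\gamma_j}{\operatorname{dist}(I,G_j)+\gamma_j}\Big)^\eta\quad\text{if }I\cap G_j=\emptyset,\tag{8}$$
$$\|A_1\cdots A_j\|_I\le\Lambda_j^C\quad\text{if }I\subset\Sigma_j.\tag{9}$$

*Proof.* On each side of $G_j$, the functions $|(E-\mu_j)/(E-c_j)|^{1/2}$ and $\varphi_{\mu_j}$ are monotone. The first is $1+O(\gamma_j/(d_j+\gamma_j))$ by Lemma 1. The second is $O((\gamma_j/(d_j+\gamma_j))^\eta)$ by (P1). This proves (8).

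Next, $|A_l|\le\min(C,1+\gamma_l/d_l)$. Use the first bound for the nearest gap and (2) for the others. This shows that every subproduct of $A_1\cdots A_j$ is bounded by $\Lambda_j^C$ on $\Sigma_j$. Each factor has variation at most $C$, and $j\le C\Lambda_j$, so (9) follows.

For the formula, recall that $R_{nn'}=\psi_n^+\psi_{n'}^-/W$, where $W$ is the Wronskian. Consider
$$F=\frac{R_{nn'}^2}{R_{nn}R_{n'n'}}=\frac{\psi_n^+\psi_{n'}^-}{\psi_n^-\psi_{n'}^+}.$$
Since $J$ is reflectionless, $|F(E\pm i0)|=1$ almost everywhere on $\Sigma$.

The function $F$ is a finite product of the ratios $\psi_{l+1}^\pm/\psi_l^\pm$ and their inverses. Each ratio is a Herglotz function up to sign, and its finite poles are zeros of $R_{ll}$. So (P3) applies to each of them.

At infinity, $F$ has a zero of order $2x$. If $\mu_j\in G_j$, it is a simple zero of $R_{nn}$. With $\psi^\pm$ normalized to be analytic and nontrivial near $\mu_j$, exactly one of $\psi_n^\pm$ vanishes there, and the zero is simple. The same holds for $\mu_j'$, and $F$ has no other zeros or poles. Thus, for suitable signs,
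$$\log|F|=-2xg+\sum_j\big(\sigma_jg(\cdot,\mu_j)+\sigma_j'g(\cdot,\mu_j')\big).$$

For $z\in\mathbb C_+$ and $\mu$ in a bounded gap,
$$g(z,\mu)=g(\mu)+\int\log|z-s|\,d\omega_\mu(s)-\log|z-\mu|=g(\mu)+\operatorname{Re}\int\frac{\varphi_\mu(s)}{s-z}\,ds .$$
The series $\phi=\sum_j(\sigma_j\varphi_{\mu_j}+\sigma_j'\varphi_{\mu_j'})$ converges absolutely in $L^1$, because $\sum\gamma_j^\eta<\infty$. Hence
$$F(z)=C_F\exp\Big(2ix\Theta(z)+\int\frac{\phi(s)}{s-z}\,ds\Big).$$
Here $C_F>0$, since $F>0$ on $(-\infty,E_-)$. By (3),
$$R_{nn'}^2=R_\nu^2\,F\prod_j\frac{(z-\mu_j)(z-\mu_j')}{(z-c_j)^2}.$$
The last product is the exponential of the Cauchy transform of a bounded real function that vanishes on $\Sigma$. It converges absolutely at almost every $E\in\Sigma$, since $d_j(E)\ge\gamma_j^{1/2}$ for large $j$ by Borel–Cantelli.

Take analytic square roots in $\mathbb C_+$ and pass to the boundary. This gives $R_{nn'}(E+i0)=\pm ik'e^{ixk}\prod A_j$ almost everywhere on $\Sigma$, with a sign independent of $E$. Stone's formula and (P2) finish the proof. ∎

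## 4. The upper bounds

Let $t$ be large. Let $N=N(t)$ be the number of bounded gaps with
$$\gamma_j^\delta\ge t^{-1/8},\quad\text{that is,}\quad\gamma_j\ge t^{-8/\eta}.$$
By (S), $\Lambda_N=t^{o(1)}$. A *chain* is a sequence $j_1<\dots<j_D\le N$ of indices of critical gaps such that
$$\Lambda_{j_{s+1}}\ge c_0/(2\epsilon_{j_s})\qquad(1\le s<D).$$
Let $D(t)\ge0$ be the maximal length of a chain.

**Proposition 4.** $\mathcal D(t)\le C\,2^{D(t)}t^{-1/3}$.

*Proof.* If $x>(1+e^2\|J\|)t$, the power series of $e^{-itJ}$ shows that the matrix entry is $O(e^{-t})$. So assume $x=O(t)$.

**Step 1: discarding the small gaps.** Put
$$p=p_N,\qquad A=A_1\cdots A_N,\qquad\kappa(E)=\int_{\Sigma_N\cap(-\infty,E]}p .$$
For $j>N$, (6) gives $p\le C\Lambda_j$ on $G_j$. So (4), (5) and (1) give
$$\sup|k-\kappa|\le\|k'1_\Sigma-p1_{\Sigma_N}\|_{L^1}\le\sum_{j>N}\Lambda_j^C\gamma_j\le Ct^{-4}.$$
Splitting at $d_j=\gamma_j^{1/2}$ and using (8) and (P1), we get $\int|A_j-1|\,dk\le C\gamma_j^{\eta/2}$. Telescoping and (9) then yield
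$$\int_\Sigma\Big|\prod_{j\ge1}A_j-A\Big|\,dk\le\sum_{j>N}\Lambda_j^C\gamma_j^{\eta/2}\le Ct^{-2}.$$
Consequently
$$\langle\delta_n,h(J)\delta_{n'}\rangle=\pm\frac1\pi\int_{\Sigma_N}h\cdot\operatorname{Re}(e^{ix\kappa}A)\,d\kappa+O(t^{-1}\|h\|_\infty).\tag{10}$$

Take $h(E)=e^{-itE}$, and use $\kappa$ as the variable on each band. The two phases are $\pm x\kappa-tE(\kappa)$, and
$$\frac{d^2E}{d\kappa^2}=-\frac{p'}{p^3},\qquad\frac{d^3E}{d\kappa^3}=\frac{3p'^2-pp''}{p^5}.$$
By van der Corput's lemma [St, Chapter VIII], an interval $I\subset\Sigma_N$ contributes at most
$$C\|A\|_I\Big(t\inf_I\Big|\frac{d^rE}{d\kappa^r}\Big|\Big)^{-1/r},\qquad r=2,3.\tag{11}$$

**Step 2: away from the inflection points.** In each band of $\Sigma_N$, the set $\{|p'|\le t^{-1/4}\}$ is a compact interval. We call it *flat*. The rest of $\Sigma_N$ consists of $2(N+1)$ intervals. On them, (7) gives $|p'|/p^3\ge\Lambda_N^{-C}t^{-1/4}$. By (9) and (11) with $r=2$, together they contribute at most
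$$\Lambda_N^Ct^{-3/8}=O(t^{-1/3}).$$

**Step 3: one flat interval.** Let $I$ be flat. Let $i=i(I)$ be the largest $j\in\{1,\dots,N\}$ with $\max_I|p_{j-1}'|>\epsilon_j$, and put $i=0$ if there is none. Thus
$$|p_{j-1}'|\le\epsilon_j\ \text{ on }I\qquad(i<j\le N).\tag{12}$$
We claim that $I$ contributes at most
$$\Lambda_i^C\gamma_i^{1/6}t^{-1/3}.\tag{13}$$

First,
$$|p_j'|\le\epsilon_j-\tfrac12\gamma_j^\delta\ \text{ on }I\qquad(\max(i,1)\le j\le N).\tag{14}$$
For $j<N$ this follows from (12), since $\epsilon_{j+1}=\epsilon_j-\gamma_j^\delta$. For $j=N$ it follows from $t^{-1/4}\le\frac12\gamma_N^\delta$.

For $i<j\le N$, (12) and (14) give $|f_j'|\le2\epsilon_j$ on $I$. By (7) and (5), on $I$ we then have
$$f_j\le\Lambda_j^C\epsilon_j^{1/3},\qquad d_j+\gamma_j\ge c\gamma_j^{3/4}.$$
So (8) gives $\|A_j\|_I\le1+C\gamma_j^{\eta/4}$. By (1), $\sum_{i<j\le N}f_j\le C$ on $I$, and $\prod_{i<j\le N}\|A_j\|_I\le C$. Also $|p_i'|\le C$ on $I$. Now (7) and (9) give
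$$\sup_Ip+\|A\|_I\le\Lambda_i^C.\tag{15}$$

Next we show that
$$p''\ge c\gamma_i^{-1/2}\ \text{ on }I.\tag{16}$$
For $i=0$ this follows from $p''\ge c_0$. Let $i\ge1$. By (14) and the definition of $i$, we have $|f_i'|\ge\frac12\gamma_i^\delta$ at some point of $I$.

Every $f_l'$ is increasing on $I$. So the oscillation of $f_i'$ on $I$ is at most that of $p'$, which is $2t^{-1/4}\le\frac14\gamma_i^\delta$. Thus $|f_i'|\ge\frac14\gamma_i^\delta$ throughout $I$. By (5), $d_i+\gamma_i\le C\gamma_i^{3/5}$ on $I$. The integral formula for $f_i$ then gives
$$p''\ge f_i''\ge\frac{3|f_i'|}{d_i+\gamma_i}\ge c\gamma_i^{-1/2}.$$

On $I$ we have $3p'^2\le3t^{-1/2}\le\frac12pp''$. Hence $|d^3E/d\kappa^3|\ge p''/(2p^4)$. Now (13) follows from (15), (16) and (11) with $r=3$.

**Step 4: counting flat intervals.** Fix $i$ and a band of $\Sigma_i$. We claim that this band contains at most $2^{D(t)}$ flat intervals with $i(I)=i$.

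Take a family of at least two such intervals, and let $X$ be its convex hull. Distinct flat intervals lie in distinct bands of $\Sigma_N$. So there is a least $j\in(i,N]$ with $G_j\subset X$.

Then $X$ lies in a band of $\Sigma_{j-1}$, on which $p_{j-1}'$ increases at rate at least $c_0$. By (12), $|p_{j-1}'|\le\epsilon_j$ at both ends of $X$, and hence throughout $X$. Therefore $G_j$ is critical and $|X|\le2\epsilon_j/c_0$.

The gap $G_j$ splits the family into two nonempty subfamilies. If the same procedure assigns the index $j'$ to one of them, then $j'>j$ and
$$\Lambda_{j'}^{-1}\le\operatorname{dist}(G_j,G_{j'})\le2\epsilon_j/c_0.$$
Repeated splitting therefore arranges the intervals as the leaves of a binary tree in which the indices along each branch form a chain. This proves the claim.

By (13) and (1), all flat intervals together contribute at most
$$2^{D(t)}t^{-1/3}\sum_{i\ge0}(i+1)\Lambda_i^C\gamma_i^{1/6}\le C\,2^{D(t)}t^{-1/3}.\qquad∎$$

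*Proof of the upper bounds in Theorem B.* In case (a), $D(t)$ is bounded.

For a chain put $y_s=\log(1/\gamma_{j_s})$. Then
$$\log(1/\gamma_s)\le y_s\le C\log t,\qquad\Lambda_{j_{s+1}}\ge ce^{\delta y_s/2}.$$
In case (b) this gives $y_{s+1}\ge e^{c'y_s}$ for $s\ge s_0$, with $s_0$ independent of the chain. After increasing $s_0$, the numbers $u_s=c'y_s/2$ satisfy $u_{s+1}\ge e^{u_s}$. Hence $D(t)\le\log^*t+O(1)$.

In case (c), for every $b>1$, condition (S) gives $y_{s+1}\ge by_s\ge1$ for $s\ge s_0(b)$. Hence $D(t)\le\log\log t/\log b+O_b(1)$. ∎

## 5. Optimality

Assume that only finitely many gaps are critical. We prove the lower bound in Theorem B(a).

**An inflection point away from the gaps.** Choose a large $j_0$ beyond all critical indices, and a zero $z_{j_0}$ of $p_{j_0}'$. If there are only finitely many gaps, let $j_0$ be the last index and put $E_*=z_{j_0}$.

Otherwise let $j>j_0$, and suppose $p_{j-1}'(z_{j-1})=0$. Then $d_j(z_{j-1})\ge\gamma_j^{2\delta}$. If not, (6) would give $|p_{j-1}'(a_j)|\le C\Lambda_j^3\gamma_j^{2\delta}\le\epsilon_j$, and $G_j$ would be critical.

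By (5), $|p_j'(z_{j-1})|\le\gamma_j^{3/2}$. So the zero $z_j$ of $p_j'$ in the band of $\Sigma_j$ containing $z_{j-1}$ satisfies $|z_j-z_{j-1}|\le\gamma_j^{3/2}/c_0$.

By (1), $z_l$ converges to a point $E_*$, and $d_j(z_l)\ge\frac12\gamma_j^{2\delta}$ for $l\ge j>j_0$. By (5), the numbers $p_{j_0}'(z_l)=-\sum_{j_0<j\le l}f_j'(z_l)$ are bounded. Hence $E_*$ is interior to a band of $\Sigma_{j_0}$. Thus, in all cases,
$$d_j(E_*)\ge c\gamma_j^{2\delta}\quad\text{for all }j.$$
The series $P_r=\sum_jf_j^{(r)}(E_*)$ converge for $r\le2$. We have $P_0,P_2>0$, and $P_1=0$ by dominated convergence.

**The contribution of $E_*$.** Take $n=x\to\infty$, $n'=0$ and $t=P_0x$. Write $E=E_*+t^{-1/3}u$ with $|u|\le1$.

For $j\le N$ we have $d_j(E_*)\ge ct^{-1/4}$, so $d_j(E)\ge\frac12d_j(E_*)$. By (5), $p'''$ is uniformly bounded on this window, and $p^{(r)}(E_*)=P_r+O(t^{-2})$ for $r\le2$. Hence, with $b=P_2/(6P_0)$,
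$$x\kappa(E)=x\kappa(E_*)+t^{2/3}u+bu^3+o(1),\qquad p(E)=P_0+o(1).$$

On the window, $|A_j-1|\le C\gamma_j^{\eta/2}$ for $j\le N$. For fixed $j$, the function $A_j$ is continuous at $E_*$, uniformly in $\mu_j,\mu_j'$. Indeed, as $r\downarrow0$, $\omega_\mu([E_*-r,E_*+r])$ decreases to $0$ uniformly in $\mu\in\overline{G_j}$ by Dini's theorem. It follows that $A(E)=A(E_*)+o(1)$. Also $c\le|A(E_*)|\le C$, because $\sum\gamma_j/d_j(E_*)<\infty$.

Choose $\chi\in C_c^\infty(-1,1)$ with $\int\chi(u)e^{ibu^3}du=1$. Apply (10) to $h(E)=e^{-itE}\chi(t^{1/3}(E-E_*))$. The term containing $e^{-ix\kappa}$ carries the factor $e^{-2it^{2/3}u}$, so it is $o(t^{-1/3})$ by the Riemann–Lebesgue lemma. The other term gives
$$t^{1/3}|\langle\delta_x,h(J)\delta_0\rangle|=\frac{P_0}{2\pi}|A(E_*)|+o(1)\ge c.$$
On the other hand, Fourier inversion gives
$$|\langle\delta_x,h(J)\delta_0\rangle|\le\int|\hat\chi(s)|\,\mathcal D(t-st^{1/3})\,ds .$$
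If $\mathcal D(t)=o(t^{-1/3})$, the right side is $o(t^{-1/3})$, a contradiction. This completes the proof of Theorem B. ∎

## 6. Quasi-periodic operators

Let $(V,\alpha)$ be admissible. By (H1) and the Thouless formula, the Lyapunov exponent is $g$, the density of states is $\nu$, and $\operatorname{cap}\Sigma=1$. By Kotani theory [Si], $H$ is reflectionless for almost every $\theta$. This suffices, because $\mathcal D(t)$ does not depend on $\theta$.

Let $m_j$ be the label of $G_j$, with $m_0=0$. Distinct gaps have distinct labels. By (H3), $|m_l|\le C\log(2+1/\gamma_j)$ for $l\le j$. By (H2),
$$\operatorname{dist}(G_i,G_l)\ge c\|(m_i-m_l)\cdot\alpha\|^C .$$
Thus (S) holds if $\beta(\alpha)=0$, and $\Lambda_j\le C\log^C(2+1/\gamma_j)$ if $\alpha$ is Diophantine. This proves Theorem A(b) and (c). Part (a) follows from Theorem B(a) and the next proposition.

**Proposition 5.** Fix $V$. For almost every Diophantine $\alpha$ with $(V,\alpha)$ admissible, only finitely many gaps are critical.

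*Proof.* We show that a critical gap with a large label forces $\alpha$ into one of a few semialgebraic sets of small measure.

**Step 1: uniform constants.** For $j\ge1$ put
$$\Theta_j(z)=\frac1\pi\int_{G_j}\frac{g(s)}{s-z}\,ds .$$
By Lemma 1, the function $\gamma_j^{-1}g(a_j+\gamma_js)1_{[0,1]}(s)$ is $\frac12$-Hölder with constant $\Lambda_j^C$. By the Plemelj–Privalov theorem, $\Theta_j$ is continuous on $\overline{\mathbb C_+}$ and bounded there by $\Lambda_j^C\gamma_j$.

For $K\in\mathbb N$, let $\mathcal G_K$ be the set of Diophantine $\alpha\in[0,1]^d$ with $(V,\alpha)$ admissible and
$$\|m\cdot\alpha\|\ge|2m|^{-K}\quad(m\ne0),\qquad\operatorname{dist}(G_i,G_j)\ge|2(m_i-m_j)|^{-K}\quad(i\ne j),$$
$$\gamma_j+\epsilon_j+\sup|\Theta_j|\le Ke^{-|m_j|/K}\quad(j\ge1).$$
Every frequency under consideration lies in some $\mathcal G_K$, modulo $\mathbb Z^d$.

Fix $K$. Let $\mathcal B_M$ be the set of $\alpha\in\mathcal G_K$ having a critical gap $G_j$ with $M\le|m_j|<2M$. We show that, for large $M$, the outer measure of $\mathcal B_M$ is $O(M^{-3/4})$. Borel–Cantelli along $M=2^s$ then proves the proposition.

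From now on constants depend only on $V,d,K$. *Negligible* means $O(M^{-s})$ for every $s$. The constant $c_0$ can be chosen independently of $\alpha$, because $g\ge\log\operatorname{dist}(\cdot,\Sigma)$.

**Step 2: smoothness in the frequency.** For every $\xi\in\mathbb R^d$, let $H_{\xi,\theta}$ be the operator with frequency $\xi$. For $z\in\mathbb C_+$ define
$$\Theta(z,\xi)=\pi+i\int_{\mathbb T^d}\langle\delta_0,\log(z-H_{\xi,\theta})\delta_0\rangle\,d\theta .$$
For $\xi\in\mathcal G_K$ this is the function $\Theta$ of Section 2. If $\operatorname{Re}z$ is bounded and $y=\operatorname{Im}z\in(0,1]$, then for each multi-index $\sigma$ of order $|\sigma|$,
$$|\partial_\xi^\sigma\Theta(z,\xi)|\le C_\sigma y^{-1-3|\sigma|}.\tag{17}$$

This is clear for $\sigma=0$. For $\sigma\ne0$, use $\partial_z\Theta=-i\int R_{00}\,d\theta$ and the Combes–Thomas bound
$$|R_{nn'}|\le Cy^{-1}e^{-c\min(y,1)|n-n'|}.$$
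By the resolvent identity, $\partial_\xi^\sigma R_{00}$ is a finite sum of expressions
$$\sum_{n_1,\dots,n_s}R_{0n_1}W_1(n_1)R_{n_1n_2}\cdots W_s(n_s)R_{n_s0}.$$
Here $1\le s\le|\sigma|$, $|W_l(n)|\le C|n|^{r_l}$ and $\sum r_l=|\sigma|$. Each expression is $O(y^{-1-3|\sigma|})$ for $y\le1$ and $O(y^{-2})$ for $y\ge1$. Integrating vertically from $y=\infty$ gives (17).

**Step 3: a local analytic model.** Put
$$\rho=M^{-1/(40d)},\qquad T=\rho^{-1/(4K)}.$$
Let $\alpha\in\mathcal B_M$, with critical gap $G_j$, and put $a=a_j$. Call $G_l$ *major* if $|m_l|\le T$, and *minor* otherwise. Define
$$\Theta_*=\Theta(\cdot,\alpha)-\sum_{l\text{ minor}}\Theta_l .$$
The subtracted sum is continuous and uniformly negligible on $\overline{\mathbb C_+}$. The function $\operatorname{Im}\Theta_*$ is the Poisson integral of $g$ restricted to the major gaps.

The major gaps are at distance at least $M^{-2K}$ from $a$. So $\Theta_*$ is real-analytic near $a$, with $\Theta_*'=\sum_{l\text{ major}}f_l$. We claim that
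$$\Theta_*''(a)\text{ is negligible},\qquad\Theta_*'''(a)\ge c_0.\tag{18}$$
The second assertion follows from positivity. For the first, note that $p_{j-1}'(a)$ is negligible because $G_j$ is critical. It differs from $\Theta_*''(a)$ by terms $\pm f_l'(a)$, $l\ne0,j$, with either $|m_l|>T$, or $|m_l|\le T$ and $\gamma_l\le\gamma_j$. Since $|f_l'(a)|\le C\gamma_l(|m_l|+M)^{3K}$, these terms have negligible sum.

Let $\Delta$ be the disc $|z-a|<\rho^{1/2}$. Major gaps are at least $(4T)^{-K}\gg\rho^{1/2}$ apart. So $\Delta$ meets at most one component $G$ of their union.

Write the value of $k$ on $G$ as $\vartheta=\pi(m'\cdot\alpha+n_0)$, where $|m'|\le T$ and $n_0$ is an integer with $|n_0|\le dT+1$. If there is no such $G$, take $G=\emptyset$, $m'=0$ and $n_0=0$. With $w=m_j-m'$ and $y_0=k(a)-\vartheta$, we have
$$M/2\le|w|\le3M,\qquad y_0/\pi\in w\cdot\alpha+\mathbb Z,\qquad M^{-2K}\le|y_0|\le\pi.\tag{19}$$

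Squaring removes the singularity at $G$, up to a negligible error. Put $u_*=(\Theta_*-\vartheta)^2$. On $\Delta\cap\mathbb R$, the continuous function $\operatorname{Im}u_*$ vanishes off $G$. It is negligible on $G$, because $\operatorname{Re}(\Theta_*-\vartheta)$ is. The function
$$v(z)=u_*(z)-\frac1\pi\int_{G\cap\Delta}\frac{\operatorname{Im}u_*(s)}{s-z}\,ds$$
has bounded imaginary part in the upper half-disc, tending to zero on the diameter. By reflection, $v$ is analytic in $\Delta$.

The difference $v-u_*$ and its first three derivatives are negligible at $a$. In particular $|v(a)|\le C$. The Borel–Carathéodory inequality then gives $|v|\le C$ for $|z-a|\le\frac12\rho^{1/2}$.

**Step 4: reduction to a few polynomials.** Choose $E_0\in\rho\mathbb Z$ and $\alpha_0\in\rho^4\mathbb Z^d$ with $|a-E_0|\le\rho$ and $|\alpha-\alpha_0|\le\rho^4$. Put $z_0=E_0+i\rho$ and
$$u(z,\xi)=\big(\Theta(z,\xi)-\pi(m'\cdot\xi+n_0)\big)^2 .$$
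For an integer $q\ge4$, to be chosen depending only on $K$ and $d$, define the real polynomial
$$U(E,\xi)=\operatorname{Re}\sum_{s<q,\ |\sigma|<q}\frac{\partial_z^s\partial_\xi^\sigma u(z_0,\alpha_0)}{s!\,\sigma!}(E-z_0)^s(\xi-\alpha_0)^\sigma .$$
It is determined by $(E_0,\alpha_0,m',n_0)$. So at most $C\rho^{-1-4d}T^{d+1}\le CM^{1/4}$ polynomials occur as $\alpha$ ranges over $\mathcal B_M$.

By (17) and Cauchy's estimates, for $|\xi-\alpha_0|\le\rho^4$,
$$|\partial_z^s\partial_\xi^\sigma u(z_0,\xi)|\le C\rho^{-2-s-3|\sigma|}.\tag{20}$$
So the Taylor polynomial in $\xi$ approximates $\partial_z^su(z_0,\alpha)$ within $C\rho^{q-2-s}$.

Also, $u(\cdot,\alpha)-v$ is negligible on $|z-z_0|\le\rho/2$. So its Taylor coefficients of order less than $q$ at $z_0$ are negligible.

Finally, $v$ is bounded on a disc of radius $\frac13\rho^{1/2}$ about $z_0$, and $|a-z_0|\le2\rho$. So its Taylor polynomial of degree $q-1$ approximates $v^{(r)}(a)$ within $C\rho^{q/2-r}$. Together these three facts give
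$$|\partial_E^rU(a,\alpha)-u_*^{(r)}(a)|\le C\rho^{q/2-3}\qquad(0\le r\le3).$$
Fix $q$ so that the right side is $O(M^{-\tau})$, where $\tau=40K+d+3$.

By (20), the $E$-derivatives of $U(\cdot,\alpha)$ of order at most four are bounded by $C\rho^{-6}\le M$ on $|E-a|\le\rho$. By (19), $U(E,\alpha)\ge\frac14M^{-4K}$ for $|E-a|\le M^{-4K-2}$. On this last interval define
$$Y(E)=\operatorname{sgn}(y_0)\sqrt{U(E,\alpha)}.$$
By the chain rule, its first four derivatives are bounded by $M^{20K}$. At $a$, its derivatives of order $0,\dots,3$ agree with those of $\Theta_*-\vartheta$ up to $O(M^{20K-\tau})$.

By (18), $Y''(a)=O(M^{20K-\tau})$, and $Y'''\ge c_0/2$ on $|E-a|\le M^{-20K-1}$. Hence there is a point $E=a+O(M^{20K-\tau})$ with
$$Y''(E)=0,\qquad Y'''(E)\ne0,\qquad|Y(E)-y_0|\le M^{-d-2}.\tag{21}$$

**Step 5: the measure estimate.** Let $\Gamma_U$ be the set of $(\xi,y)\in[0,1]^d\times[-4,4]$ such that, for some real $E$,
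$$U(E,\xi)=y^2>0,\qquad\partial_E^2\sqrt U(E,\xi)=0,\qquad\partial_E^3\sqrt U(E,\xi)\ne0 .$$
This set is semialgebraic, with complexity bounded in terms of $q$ and $d$. Its fibre over each $\xi$ is finite, because the relevant $E$ are simple zeros of the polynomial $2UU_{EE}-U_E^2$.

For $1\le e\le d$, let $\mathcal S_{U,e}$ be the set of $\xi$ for which there are $y$ and $w\in\mathbb Z^d$ with
$$(\xi,y)\in\Gamma_U,\qquad M/2\le|w|=|w_e|\le3M,\qquad\|w\cdot\xi-y/\pi\|\le M^{-d-2}.$$
These sets are semialgebraic, hence measurable. By (19) and (21), they cover $\mathcal B_M$.

Fix all coordinates of $\xi$ except $\xi_e$. By uniform cell decomposition [vdD], the resulting slice of $\Gamma_U$ is a union of $O(1)$ points and $O(1)$ graphs of $C^1$ functions $y(\xi_e)$ over intervals. We may arrange that on each interval either $|y'|\ge M$ throughout or $|y'|<M$ throughout. The number of pieces is bounded independently of $M$ and of the coefficients of $U$.

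An interval of the first kind has length at most $8/M$, because $|y|\le4$.

On an interval of the second kind, the derivative of $w\cdot\xi-y/\pi$ has modulus between $M/6$ and $4M$. So this function is within $M^{-d-2}$ of an integer on a set of measure $O(M^{-d-2})$. There are $O(M^d)$ choices of $w$.

By Fubini's theorem, $|\mathcal S_{U,e}|=O(1/M)$. Summing over $e$ and over the $O(M^{1/4})$ polynomials gives the bound $O(M^{-3/4})$. This proves Proposition 5 and Theorem A. ∎

## 7. Limit-periodic operators

Let $J$ be a Jacobi matrix with off-diagonal entries bounded away from zero. It is in the *Pastur–Tkachenko class* if there are $q_l$-periodic Jacobi matrices $J_l$, with $q_l\mid q_{l+1}$, such that $e_l=\|J-J_l\|$ satisfies $e^{bq_{l+1}}e_l\to0$ for every $b$.

**Corollary 6.** For such $J$ and every $\varepsilon>0$, we have $\|e^{-itJ}\|_{\ell^1\to\ell^\infty}\le C_\varepsilon(\log t)^\varepsilon t^{-1/3}$.

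*Proof.* By [DFY] we may assume that $J$ is not periodic. It is reflectionless by [LP, Proposition 3.2], so it remains to check (S).

Suppose $2e_l<\gamma_j$. The spectra of $J$ and $J_l$ are within Hausdorff distance $e_l$. So between any two components of $\mathbb R\setminus\Sigma_j$, each shortened by $e_l$ at its finite ends, there lies a full band of $J_l$. Such a band has length at least $e^{-Cq_l}$, because the derivative of the discriminant is bounded by $e^{Cq_l}$. Hence $\Lambda_j\le e^{Cq_l}$ if $l$ is large. In particular, every $\Lambda_j$ is finite.

For large $j$, take the least $l$ with $2e_l<\gamma_j$. Then $\gamma_j\le2e_{l-1}$, so $q_l=o(\log(1/\gamma_j))$. This gives (S), and Theorem B(c) applies. ∎
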